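\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\N}{\mathrm N}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\diag}{\operatorname{diag}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Gaps between critical zeros]{Gaps between critical zeros of $L$-functions over a quadratic field: A unitary period approach}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Pi$ be a cuspidal automorphic representation of $GL_2$ over a real or imaginary quadratic field. Suppose that $\Pi$ is not a base change and that the norm of its conductor is a square. We prove that up to height $T$ there are $O(T^2H^{-3})$ gaps of length at least $H$ between consecutive zeros of odd order of $L(s,\Pi)$ on the critical line. So this $L$-function of degree four has $\gg T^{1/2}$ such zeros up to height $T$, and it has one in every interval $[T,T+CT^{2/3}]$.

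The proof writes the Fourier transform of Hardy's function as an average of a cusp form along a long curve which stays close to a Hirzebruch--Zagier cycle. It uses no bound towards the Ramanujan conjecture and no second moment of $L(s,\Pi)$.
\end{abstract}
\maketitle

\section{Introduction}

Hardy \cite{Ha} proved that the Riemann zeta function has infinitely many zeros on the critical line. Hardy and Littlewood \cite{HL} then counted these zeros and bounded the gaps between them, and Selberg \cite{Se} showed that they are a positive proportion of all zeros. For $L$-functions of degree two there are parallel results, from Wilton \cite{Wi} to Hafner \cite{Haf}. All of these arguments compare the integral of a real valued function $Z(t)$ with the integral of $|Z(t)|$. In higher degree, the required cancellation in the first integral is much harder to find.

In this paper we study the standard $L$-function of a Hilbert or Bianchi cusp form over a quadratic field $K$. Let $\Pi$ be a unitary cuspidal automorphic representation of $GL_2$ over $K$, of conductor $\mathfrak n$, and let $\Pi'$ be its Galois conjugate. The series
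\[
L(s,\Pi)=\sum_{\mathfrak a}\frac{\lambda_\Pi(\mathfrak a)}{(\N\mathfrak a)^s}=\sum_{n=1}^\infty\frac{a_n}{n^s}
\]
has degree four over $\Q$. If $\Pi\cong\Pi'$, then $\Pi$ is a base change and the series is a product of two $L$-functions of degree two \cite{La}. Otherwise it is the $L$-function of a cuspidal representation of $GL_4$ over $\Q$ \cite{AC}, and this is the case we treat.

\begin{theorem}\label{gaps}
Assume that $\Pi\not\cong\Pi'$ and that $\N\mathfrak n$ is a square. Then the numbers $\gamma>0$ for which $\frac12+i\gamma$ is a zero of odd order of $L(s,\Pi)$ form an infinite sequence $\gamma_1<\gamma_2<\cdots$. For all $T,H\ge1$,
\begin{equation}\label{eq:gaps}
\#\{n:\ \gamma_n\le T,\ \gamma_{n+1}-\gamma_n\ge H\}\ll_\Pi \frac{T^2}{H^3}.
\end{equation}
Moreover
\[
\gamma_{n+1}-\gamma_n\ll_\Pi\gamma_n^{2/3},\qquad\text{and}\qquad \#\{n:\gamma_n\le T\}\gg_\Pi T^{1/2}\quad\text{for large }T.
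\]
\end{theorem}

There is no restriction on the class number, the central character or the archimedean type. The condition on $\mathfrak n$ holds at level one, and whenever $\mathfrak n$ is generated by a rational integer. We do use this condition, and we prove nothing for other conductors. The expected number of critical zeros is of order $T\log T$, which the method does not reach.

Elliptic curves over real quadratic fields are modular \cite{FLS}. Together with Faltings's isogeny theorem, this gives the following.

\begin{cor}
Let $E$ be an elliptic curve over a real quadratic field $K$ which is not isogenous over $K$ to its conjugate, and whose conductor has square norm. Then the conclusions of Theorem \ref{gaps} hold for the zeros of $L(E/K,s)$ on the line $\Re s=1$.
\end{cor}

\section{Setup of the problem}

This section is heuristic and is not used in the proofs. Let $D$ be the discriminant of $K$. The conductor of $L(s,\Pi)$ over $\Q$ is $D^2\N\mathfrak n$, which we write as $q^2$. Let $Z(t)$ be Hardy's function, so that $Z$ is real and $|Z(t)|=|L(\frac12+it,\Pi)|$.

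The average of $|Z|$ over a long interval is $\gg1$. Suppose that $Z$ keeps its sign on each of $B$ disjoint intervals of length $H$ at height $T$. Let $w$ be a sum of bump functions on these intervals, each taken with the sign of $Z$. Then $\int Zw\gg BH$. On the other hand, the approximate functional equation and stationary phase suggest that $\int Zw$ behaves like
\begin{equation}\label{eq:heur}
T^{-1/2}\sum_n a_n\,e\big(-2\sqrt{n/q}\,\big)\,w\big(2\pi\sqrt{n/q}\,\big),\qquad e(x)=e^{2\pi ix}.
\end{equation}
This sum has about $T^2$ terms, so its trivial bound is $T^{3/2}$. To find any zero we must get below $T$.

Suppose $K$ is imaginary and write $n=|\mu|^2$ with $\mu\in K$. The exponential in \eqref{eq:heur} is the oscillating factor in the Fourier transform of a circle. So \eqref{eq:heur} is essentially an average of a cusp form on hyperbolic $3$-space along circles close to $|z|^2=1/q$, at height $1/T$. The boundedness of the form gives the estimate $O(T)$.

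To go further we use that $q$ is rational. The hemisphere over the circle $|z|^2=1/q$ is then the zero set of a rational Hermitian form, and it covers a surface of finite area in the Bianchi manifold. Our circles wind many times around a neighborhood of this surface, and the different windings are almost orthogonal. This should save the square root of their number and give
\[
\int Z(t)w(t)\,dt\ \ll\ \frac TH\,(BH)^{1/2}+o(BH).
\]
Comparing with the lower bound gives $B\ll T^2H^{-3}$. Theorem \ref{main} is the rigorous form of this estimate.

\section{Relation to other papers on moments and periods}

For $K=\Q\times\Q$ and an Eisenstein series in place of $\Pi$, Hardy's function is $|\zeta(\frac12+it)|^4$. Using sums of Kloosterman sums, Iwaniec \cite{Iw} bounded the integral of this function over $B$ disjoint intervals of length $H\ge T^{1/2}$ by
\[
T^\varepsilon\big(BH+B^{1/2}H^{-1/2}T\big).
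\]
Motohashi \cite{Mo} later found an exact spectral formula for the fourth moment. Theorem \ref{main} is an analogue of Iwaniec's estimate in which the main term $BH$ is absent. The classical proofs split the $L$-function into two factors of degree two and arrive at a shifted convolution sum. When $K$ is a field and $\Pi\not\cong\Pi'$ there is no such splitting.

Reznikov \cite{Re} and Michel and Venkatesh \cite[\S4.5]{MV} explained Motohashi's formula as two ways of computing the period of a product of two forms over the split torus, and Nelson \cite{Ne} made this rigorous. We use the same idea with non-split groups. The split torus is replaced by the torus of elements of norm one in $K$, and the diagonal copy of $GL_2$ by a unitary group. The orbits of that group are the cycles of Hirzebruch and Zagier \cite{HZ}. The connection between their periods and base change, which removes our main term, is due to Harder, Langlands and Rapoport \cite{HLR}. We do not expand spectrally on the cycle. A direct geometric estimate handles both signs of $D$ at once and loses no factor $T^\varepsilon$.

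The final passage from integrals of $Z$ to zeros is the argument of \cite{HL}. We know of no published lower bound for the number of critical zeros of these $L$-functions.

\section{Details of Paper}

Section \ref{sec:prelim} fixes notation and chooses a cusp form in $\Pi$. Section \ref{sec:main} states the main estimate for $\int Zw$. In Section \ref{sec:period} we show that the unitary periods of $\Pi$ vanish.

Section \ref{sec:lemmas} contains two lemmas about long curves in quotients of $SL_2(\R)$. The first is a standard equidistribution statement with a small power saving. The second gives a square root saving when the curves are averaged against an oscillating weight, and it is the source of our exponents.

In Section \ref{sec:geom} we express $\int Zw$ through Hecke's integral, rewrite that integral in terms of such curves, and cut it into pieces $A_X$ according to the frequency $X$ of $w$. Section \ref{sec:AX} estimates the pieces, and Section \ref{sec:together} adds them up. Theorem \ref{gaps} is deduced in Section \ref{sec:zeros}.

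\section{Preliminaries}\label{sec:prelim}

From now on $\Pi$ satisfies the hypotheses of Theorem \ref{gaps}, and $q=|D|\sqrt{\N\mathfrak n}$, a positive integer. Implied constants may depend on $\Pi$.

\subsection{Notation}
Conjugation in $K$ is written $x\mapsto x'$, with norm $\N$ and trace $\Tr$. We have
\[
K_\infty=K\otimes\R=\R\oplus\R\iota,\qquad \iota'=-\iota,\qquad \iota^2=\epsilon,
\]
where $\epsilon=\pm1$ is the sign of $D$. Real numbers are always embedded in $K_\infty$ in this way. We write $\A_K$ and $\A$ for the adeles of $K$ and $\Q$, $\A_K^1$ for the ideles of absolute value one, and $\widehat{\mathcal O}^\times$ for the product of the local unit groups at the finite places. For a group $\mathbf G$ over $\Q$ put $[\mathbf G]=\mathbf G(\Q)\backslash\mathbf G(\A)$. Quotients of finite volume carry probability measures unless we say otherwise. Let
\[
a(y)=\begin{pmatrix}y&0\\0&1\end{pmatrix},\quad n(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\quad \bar n(x)=\begin{pmatrix}1&0\\x&1\end{pmatrix},\quad J=\begin{pmatrix}0&1\\ \epsilon&0\end{pmatrix},
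\]
and let $d(y)=\diag(y^{1/2},y^{-1/2})$ for real $y>0$.

Twisting $\Pi$ by an imaginary power of $|\det|$ translates the zeros vertically, and affects neither the hypotheses nor the conclusions of Theorem \ref{gaps}. So we assume that the central character $\omega_\Pi$ is trivial on the positive reals. Then $a(y)$ and $d(y)$ act in the same way on $\Pi$.

\subsection{Hardy's function}
The series $L(s,\Pi)$ converges absolutely for $\Re s>1$. It continues to an entire function of polynomial growth in vertical strips. Put $\Gamma_\R(s)=\pi^{-s/2}\Gamma(s/2)$. There are $\mu_1,\dots,\mu_4$ with $\Re\mu_j>-\frac12$ such that, with
\[
\gamma(s)=q^s\prod_{j=1}^4\Gamma_\R(s+\mu_j),\qquad \Lambda(s)=\gamma(s)L(s,\Pi),
\]
we have $\Lambda(s)=\varepsilon_\Pi\overline{\Lambda(1-\bar s)}$ and $|\varepsilon_\Pi|=1$; see \cite{JL}. Let $\Theta(t)$ be a continuous argument of $\varepsilon_\Pi^{-1/2}\gamma(\frac12+it)$. Then
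\[
Z(t)=e^{i\Theta(t)}L(\tfrac12+it,\Pi)
\]
is real. It changes sign exactly at the critical zeros of odd order. By Stirling's formula, for large $t$,
\begin{equation}\label{eq:stirling}
\Theta(t)=t\log q+2t\log\frac t{2\pi e}+\Theta_0(t),\qquad \Theta_0^{(j)}(t)\ll_j t^{-j}\quad(j\ge1).
\end{equation}
The Phragm\'en--Lindel\"of principle gives $L(s,\Pi)\ll(1+|s|)^3$ for $0\le\Re s\le1$.

\subsection{The cusp form}
Put $\beta=q^{-1/2}$. Choose $f\in C_c^\infty(K_\infty^\times)$ equal to $1$ on a neighborhood of the real segment $\{\lambda/(2\pi\beta):1\le\lambda\le6\}$. If $K$ is real, take $f$ of product type. We use the additive character of $K\backslash\A_K$ whose archimedean part is $e(\Tr x)$.

Let $\phi\in\Pi$ be the smooth vector with Whittaker function $\prod_vW_v$, chosen as follows. At a finite place, $W_v$ is invariant under $a(\mathcal O_v^\times)$ and its zeta integral is $L(s,\Pi_v)$. At infinity, $W_\infty(a(x))=f(x)$. This is possible because the smooth Kirillov model contains all compactly supported smooth functions (see \cite[\S3.2]{MV}). As $\phi$ is cuspidal, $\phi$ and all of its right derivatives are bounded.

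For $\sigma\in\R$ and $y>0$ define
\begin{equation}\label{eq:G}
G(\sigma,y)=\int_{K^\times\backslash\A_K^1}\phi\big(a(\xi e^\sigma)\,n(-\beta)\,a(y)\big)\,d\xi .
\end{equation}
This function is bounded, and for fixed $y$ it decays rapidly in $\sigma$. The idele $e^\sigma$ has absolute value $e^{2\sigma}$. So after multiplying $\phi$ by a constant, Hecke's integral representation \cite[\S11]{JL} reads
\begin{equation}\label{eq:hecke}
\int_{-\infty}^\infty G(\sigma,y)e^{2it\sigma}d\sigma=L(\tfrac12+it,\Pi)\,I(t,y),
\end{equation}
where
\[
I(t,y)=\int_{K_\infty^\times}f(xy)\,e(-\beta\Tr x)\,|\N x|^{it}\,d^\times x .
\]

\section{Explicit main result}\label{sec:main}

For $H\ge 1$ and $w\in C_c^\infty(\R)$ put
\[
\mathcal N_H(w)=\|w\|_2+H\|w'\|_2+H^2\|w''\|_2 .
\]

\begin{theorem}\label{main}
There is $\kappa>0$, depending only on $\Pi$, with the following property. For all large $T$, all $1\le H\le T$, and all smooth $w$ supported in $[T,3T]$,
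\[
\int Z(t)w(t)\,dt\ \ll\ \frac TH\,\mathcal N_H(w)+T^{-\kappa}\|w\|_1 .
\]
\end{theorem}

\section{Vanishing of the unitary period}\label{sec:period}

For $r\in\Q^\times$ let $\mathbf U_r$ be the unitary group over $\Q$ of the Hermitian form $\N x-r\N y$ on $K^2$, and let $\mathbf{SU}_r$ be its subgroup of determinant one. Let $\mathbf T$ be the torus of elements of norm one in $K$. Then $\mathbf U_r=\mathbf{SU}_r\rtimes a(\mathbf T)$. The following is the easy direction of the criterion for base change in \cite{HLR}.

\begin{prop}\label{vanish}
For every $r\in\Q^\times$ and every smooth $\varphi\in\Pi$,
\[
\int_{[\mathbf T]}\int_{[\mathbf{SU}_r]}\varphi(x\,a(\tau))\,dx\,d\tau=0 .
\]
\end{prop}

\begin{proof}
This is the integral of $\varphi$ over $[\mathbf U_r]$. It converges because $\varphi$ is bounded, and it is a $\mathbf U_r(\A)$-invariant functional on $\Pi$. Suppose it is not zero.

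Let $p=\mathfrak p\mathfrak p'$ be a split prime, and put $S=\diag(1,-r)$. Inside $GL_2(K_{\mathfrak p})\times GL_2(K_{\mathfrak p'})$, the group $\mathbf U_r(\Q_p)$ consists of the pairs $(g,S^{-1}\,{}^tg^{-1}S)$. So there is a nonzero invariant pairing between $\Pi_{\mathfrak p}$ and the representation $g\mapsto\Pi_{\mathfrak p'}({}^tg^{-1})$. The latter is the contragredient of $\Pi_{\mathfrak p'}$. Hence $\Pi_{\mathfrak p}\cong\Pi_{\mathfrak p'}$.

At an inert prime, every unramified representation is isomorphic to its conjugate. Thus $\Pi$ and $\Pi'$ agree at almost all places. Strong multiplicity one gives $\Pi\cong\Pi'$, contrary to our hypothesis.
\end{proof}

\section{Group-theoretic lemmas}\label{sec:lemmas}

In this section $\Gamma$ is a lattice in $SL_2(\R)$ and $\eta\in C_c^\infty(\R)$. Constants may depend on both. Using a partition of unity and conjugating $\Gamma$ by elements $e^{\theta J}$, we may assume in the proofs that $\eta$ is supported in a small neighborhood of $0$ inside $(-\frac14,\frac14)$.

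The first lemma is Margulis's thickening argument, as in \cite{EM}.

\begin{lemma}\label{low}
There are $0<\delta\le1$ and $A\ge1$ such that the following holds. If $F$ is a smooth function on $\Gamma\backslash SL_2(\R)$ whose right derivatives of order at most $A$ are bounded by $1$, then for $0<y\le1$,
\[
\int\eta(\theta)F(e^{\theta J}d(y))\,d\theta=\int\eta(\theta)\,d\theta\int_{\Gamma\backslash SL_2(\R)}F(h)\,dh+O(y^\delta).
\]
\end{lemma}

\begin{proof}
Let $P$ be the lower triangular subgroup. Since $J$ is not in its Lie algebra, $(\theta,p)\mapsto e^{\theta J}p$ gives coordinates near the identity. In these coordinates Haar measure is $d\theta\,dp$, where $dp$ is a right Haar measure on $P$.

Let $\chi_\varrho\ge0$ be a bump function of mass one on the $\varrho$-neighborhood of $1$ in $P$. For $p$ in its support, $d(y)^{-1}p\,d(y)$ is within $O(\varrho)$ of the identity. So our integral equals
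\[
\iint\eta(\theta)\chi_\varrho(p)F(e^{\theta J}p\,d(y))\,d\theta\,dp+O(\varrho).
\]
The double integral is a matrix coefficient of $d(y)$ on $L^2(\Gamma\backslash SL_2(\R))$. By exponential mixing of the geodesic flow \cite{Ra}, such a coefficient differs from the product of the two mean values by $O(y^{\delta_0})$ times the product of two Sobolev norms of a fixed order, for some $\delta_0>0$. Here the Sobolev norms are $O(1)$ and $O(\varrho^{-A_0})$ for some $A_0$. Now take $\varrho$ to be a small power of $y$.
\end{proof}

For $\epsilon=-1$, the next lemma is a geometric form of the spectral estimate behind Selberg's exponent $\frac23$ in the hyperbolic circle problem.

\begin{lemma}\label{high}
Let $F$ be a smooth function on $\Gamma\backslash SL_2(\R)$ such that
\[
\partial_\nu^jF(he^{\nu J})\ll_j1\qquad(j\ge0),
\]
uniformly in $h$. Let $0<X\le\frac18$ and $U\ge1$, and let
\[
k(z)=\rho(z)\int b(\lambda)e^{i\lambda p(z)}\,d\lambda .
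\]
Here $b\in L^1(\R)$ vanishes on $(-U,U)$, $\rho$ is smooth and supported in $[\frac12,2]$, and $p$ is real. We assume that $p'\ge1$ and $\rho^{(j)},p^{(j+1)}\ll_j1$ on $[\frac12,2]$ for $j\ge0$. Then for every integer $M\ge1$,
\[
\iint\eta(\theta)k(z)F(e^{\theta J}d(Xz))\,d\theta\,dz\ \ll_M\ X^{1/2}\|k\|_2+X^{-1/2}U^{-M}\|b\|_1 .
\]
\end{lemma}

\begin{proof}
We first introduce a third variable. Cutting off the fundamental solution of $\partial_\nu^{2M+2}$ gives $\chi_0,\chi_1\in C_c^{2M}(-\frac14,\frac14)$ with
\[
g(0)=\int\big(\chi_0(\nu)g(\nu)+\chi_1(\nu)g^{(2M+2)}(\nu)\big)d\nu
\]
for all smooth $g$. Apply this to $g(\nu)=F(he^{\nu J})$. It is then enough to bound
\[
\mathcal I=\iiint\eta(\theta)k(z)\chi(\nu)F(h)\,d\theta\,dz\,d\nu,\qquad h=e^{\theta J}d(Xz)e^{\nu J},
\]
where $\chi\in C_c^{2M}(-\frac14,\frac14)$ is fixed and $F$ is any bounded function on $\Gamma\backslash SL_2(\R)$.

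\smallskip
\emph{Coordinates.} Let $\Omega$ be the set of these $h$ with $|\theta|,|\nu|\le\frac14$ and $\frac12\le z\le2$. The matrix $R=\diag(-1,1)$ anticommutes with $J$, so
\[
e^{\theta J}\diag(s_1,s_2)e^{\nu J}=\frac{s_2+s_1}2\,e^{(\theta+\nu)J}+\frac{s_2-s_1}2\,e^{(\theta-\nu)J}R .
\]
These are polar coordinates on the two summands of $M_2(\R)=\R[J]\oplus\R[J]R$. Hence $(\theta,s_1,s_2,\nu)$, with $|s_1|<s_2$ and $|\theta|,|\nu|<1$, are smooth coordinates on an open subset of $M_2(\R)$. The matrix $X^{1/2}h$ has $s_1=Xz^{1/2}$ and $s_2=z^{-1/2}$. So $X^{1/2}\Omega$ lies in a compact part of that open set which is independent of $X$, and
\begin{equation}\label{eq:coords}
\theta,\ z,\ \nu\ \text{ are fixed smooth functions of the matrix }X^{1/2}h.
\end{equation}

With $x=Xz$, differentiating a path in $\Omega$ gives
\begin{equation}\label{eq:MC}
e^{\nu J}\,h^{-1}\dot h\,e^{-\nu J}=\dot\theta\begin{pmatrix}0&x^{-1}\\ \epsilon x&0\end{pmatrix}+\frac{\dot z}{2z}\begin{pmatrix}1&0\\0&-1\end{pmatrix}+\dot\nu J .
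\end{equation}
So, suitably normalized, Haar measure on $\Omega$ is $dh=X^{-1}m(z)\,d\theta\,dz\,d\nu$, where $m(z)=z^{-2}-X^2\asymp1$.

Put $\Psi(h)=\eta(\theta)k(z)\chi(\nu)/m(z)$ on $\Omega$, and $\Psi=0$ elsewhere. Then $\mathcal I=X\int\Psi F\,dh$. Folding onto $\Gamma\backslash SL_2(\R)$ and applying the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:CS}
|\mathcal I|^2\ll X^2\sum_{\gamma\in\Gamma}\Big|\int\Psi(\gamma h)\overline{\Psi(h)}\,dh\Big| .
\end{equation}
Each integral is at most $\|\Psi\|_2^2\ll X^{-1}\|k\|_2^2$. So for any fixed $C$, the terms with $\|\gamma\|\le C$ contribute $O(X\|k\|_2^2)$ to \eqref{eq:CS}.

\smallskip
\emph{The remaining terms.} Suppose that $h$ and $h_1=\gamma h$ both lie in $\Omega$. Let $(\theta_1,z_1,\nu_1)$ be the coordinates of $h_1$, and put $\alpha=\nu_1-\nu$. Write $e^{\alpha J}=c_\alpha+s_\alpha J$. Since $|\alpha|\le\frac12$, we have $c_\alpha\asymp1$ and $|s_\alpha|\asymp|\alpha|$. Now
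\[
\gamma=h_1h^{-1}=e^{\theta_1J}\begin{pmatrix}c_\alpha\sqrt{z_1/z}&s_\alpha X\sqrt{zz_1}\\ \epsilon s_\alpha/(X\sqrt{zz_1})&c_\alpha\sqrt{z/z_1}\end{pmatrix}e^{-\theta J},
\]
so $\|\gamma\|\asymp1+|\alpha|/X$. In particular $\|\gamma\|\ll X^{-1}$, and a comparison of volumes shows that only $O(X^{-2})$ elements $\gamma$ occur. If $C$ is large enough and $\|\gamma\|>C$, then $|\alpha|\asymp X\|\gamma\|$.

Fix such a $\gamma$, fix $z$ and $\nu$, and let $\theta$ vary. We have $h_1^{-1}\dot h_1=h^{-1}\dot h$. Apply \eqref{eq:MC} to both sides, conjugate by $e^{\nu_1J}$, and compare the upper left entries. This gives
\[
\frac1{2z_1}\frac{dz_1}{d\theta}=-\epsilon\,s_\alpha c_\alpha\,(x^{-1}-x),\qquad\text{and so}\qquad\Big|\frac{dz_1}{d\theta}\Big|\asymp\|\gamma\| .
\]
Every $\theta$-derivative of $X^{1/2}h_1=\gamma X^{1/2}h$ is $O(\|\gamma\|)$. By \eqref{eq:coords}, the $j$-th derivatives of $\theta_1,z_1,\nu_1$ are therefore $O_j(\|\gamma\|^j)$.

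Insert the definition of $k(z_1)$ into $\Psi(\gamma h)$. For each $\lambda$, the $\theta$-integral in \eqref{eq:CS} becomes
\[
\int\overline{\eta(\theta)}\,\eta(\theta_1)\chi(\nu_1)\frac{\rho(z_1)}{m(z_1)}\,e^{i\lambda p(z_1)}\,d\theta .
\]
The amplitude, extended by zero where $h_1\notin\Omega$, is of class $C^{2M}$, and its $j$-th derivative is $O(\|\gamma\|^j)$. The phase has derivative of size $|\lambda|\,\|\gamma\|$, and its $j$-th derivative is $O(|\lambda|\,\|\gamma\|^j)$. Integrating by parts $2M$ times bounds the integral by $O(|\lambda|^{-2M})$.

Since $\|k\|_1\ll\|b\|_1$, the terms with $\|\gamma\|>C$ contribute to \eqref{eq:CS} at most a constant times
\[
X^2\cdot X^{-2}\cdot X^{-1}\|k\|_1\|b\|_1U^{-2M}\ll X^{-1}U^{-2M}\|b\|_1^2 .
\]
This proves the lemma.
\end{proof}

\section{Taking the geometric side of Hecke's integral}\label{sec:geom}

\subsection{From $Z$ to $G$}
The value of $\beta$ was chosen so that the local integral in \eqref{eq:hecke} has the phase of Hardy's function.

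\begin{lemma}\label{phase}
For large $T$ there is a smooth function $\omega$ on $[T,3T]$, with $|\omega|\gg1$ and $\omega^{(j)}\ll_jT^{-j}$, such that
\[
I(t,y)=T^{-1}e^{i\Theta(t)}\omega(t)+O(T^{-10})
\]
for $T\le t\le3T$ and $1/T\le y\le2/T$.
\end{lemma}

\begin{proof}
Substitute $x=tz/(2\pi\beta)$ and use $\beta^{-2}=q$. We get
\[
I(t,y)=\exp\Big(it\log q+2it\log\frac t{2\pi e}\Big)\,B\Big(t,\frac{ty}{2\pi\beta}\Big),
\]
where
\[
B(t,\lambda)=\int_{K_\infty^\times}f(\lambda z)\exp\big(it(\log|\N z|-\Tr z+2)\big)\,d^\times z .
\]
The phase has only one critical point, namely $z=1$. It is nondegenerate, and the critical value is $0$. For $1\le2\pi\beta\lambda\le6$, the amplitude equals $1$ on a fixed neighborhood of this point. Stationary phase in two variables \cite[Ch.~VIII]{St} gives
\[
B(t,\lambda)=c_1t^{-1}+O(t^{-2}),\qquad \partial_t^j\partial_\lambda^lB(t,\lambda)\ll_{j,l}t^{-1-j},
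\]
with $c_1\ne0$. By \eqref{eq:stirling}, the function $\omega(t)=Te^{-i\Theta(t)}I(t,1/T)$ has the stated properties.

The difference $I(t,y)-I(t,1/T)$ is an integral whose amplitude vanishes near the critical point. So it is $O(T^{-10})$.
\end{proof}

Let $w$ and $H$ be as in Theorem \ref{main}, and put
\[
\widetilde w(\sigma)=\int\frac{w(t)}{\omega(t)}e^{2it\sigma}\,dt .
\]
By Lemma \ref{phase} and Plancherel's theorem,
\begin{equation}\label{eq:wt}
\|\widetilde w\|_\infty\ll\|w\|_1,\qquad \|\widetilde w\|_2+H^2\|\sigma^2\widetilde w\|_2\ll\mathcal N_H(w).
\end{equation}
Fix $V\in C_c^\infty(1,2)$ with $\int V(y)\,dy/y=1$. Multiply \eqref{eq:hecke} by $Tw(t)/\omega(t)$, integrate over $t$, and average over $y$. By Lemma \ref{phase},
\begin{equation}\label{eq:ZG}
\int Z(t)w(t)\,dt=T\iint G(\sigma,y)\,\widetilde w(\sigma)\,V(Ty)\,d\sigma\,\frac{dy}y+O(T^{-1}\|w\|_1).
\end{equation}

\subsection{From $G$ to unitary cycles}
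Here and below we write
\[
v=\tanh(\sigma/2).
\]

\begin{prop}\label{cycles}
There are finitely many triples $(\Gamma_l,\Phi_l,\eta_l)$ with the following properties. Each $\Gamma_l$ is a lattice in $SL_2(\R)$, and $\eta_l\in C_c^\infty(\R)$. Each $\Phi_l$ is a smooth function on $GL_2(K_\infty)$, invariant on the left under $\Gamma_l$ and under positive real scalars, and $\Phi_l$ and all of its right derivatives are bounded. Moreover:
\begin{enumerate}
\item For all $\sigma\in\R$ and $0<y\le1$,
\[
G(\sigma,y)=\sum_l\int\eta_l(\theta)\,\Phi_l\Big(e^{\theta J}\,n(v/\iota)\,a\big(y(1-v^2)\big)\Big)d\theta+O(y).
\]
\item For every $g\in GL_2(K_\infty)$,
\[
\sum_l\int\eta_l(\theta)\,d\theta\int_{\Gamma_l\backslash SL_2(\R)}\Phi_l(hg)\,dh=0 .
\]
\end{enumerate}
\end{prop}

\begin{proof}
The integrand in \eqref{eq:G} is a function on the compact Lie group $K^\times\backslash\A_K^1/\widehat{\mathcal O}^\times$. The identity component of this group is the image of $\{e^{2\iota\theta}:\theta\in\R\}\subset\mathbf T(\R)$. So $G(\sigma,y)$ is the average of the integrals
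\[
G_\xi(\sigma,y)=\int_{[\mathbf T]}\phi\big(a(\tau\xi e^\sigma)\,n(-\beta)\,a(y)\big)\,d\tau
\]
over representatives $\xi=\xi_\infty\xi_f\in\A_K^1$ of the finitely many components. It is enough to prove the proposition for one $G_\xi$.

Put $b=-\beta\xi_\infty$ and $r=\N b=\N\xi_\infty/q$. Since $|\N\xi_\infty|=|\xi_f|^{-1}$ is rational and $q$ is an integer, we have $r\in\Q^\times$. This is the only place where the hypothesis on $\N\mathfrak n$ is used. Let
\[
g_0=\begin{pmatrix}\iota b&b\\-\iota&1\end{pmatrix}.
\]
On the vector $g_0\,{}^t(x_1,x_2)$, the form $\N x-r\N y$ takes the value $2r\iota(x_1x_2'-x_1'x_2)$. Hence
\[
\mathbf{SU}_r(\R)=g_0\,SL_2(\R)\,g_0^{-1}.
\]
Also $g_0J=\diag(\iota,-\iota)g_0$, and therefore
\begin{equation}\label{eq:torus}
a(e^{2\iota\theta})\,g_0=e^{\iota\theta}g_0\,e^{\theta J}.
\end{equation}
Put $c_0=-1/(2\iota\beta)$. Multiplying out, we find
\begin{align}
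g_0^{-1}a(\xi_\infty e^\sigma)n(-\beta)a(y)&=\begin{pmatrix}e^\sigma y&(e^\sigma-1)/(2\iota)\\ \iota e^\sigma y&(e^\sigma+1)/2\end{pmatrix}a(c_0)\notag\\
&=\frac{e^\sigma+1}2\,n(v/\iota)\,a\big(y(1-v^2)\big)\,\bar n\big(\iota y(1+v)\big)\,a(c_0).\label{eq:bruhat}
\end{align}

The quotient $[\mathbf T]$ is compact, and $\mathbf T(\R)=\{\pm e^{2\iota\theta}\}$. A smooth partition of unity therefore gives finitely many $\tau_l\in\mathbf T(\A_f)$ and $\eta_l^0\in C_c^\infty(\R)$ such that
\begin{equation}\label{eq:partition}
\int_{[\mathbf T]}\varphi(\tau)\,d\tau=\sum_l\int\eta_l^0(\theta)\,\varphi(\tau_le^{2\iota\theta})\,d\theta
\end{equation}
for all continuous $\varphi$ on $[\mathbf T]$ which are invariant under $\mathbf T(\A_f)\cap\widehat{\mathcal O}^\times$. Define
\[
\Phi_l(g)=\phi\big(a(\tau_l\xi_f)\,g_0\,g\,a(c_0)\big),\qquad \eta_l(\theta)=\omega_\Pi(e^{\iota\theta})\,\eta^0_l(\theta).
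\]
Let $\mathcal K_l$ be a compact open subgroup of $\mathbf{SU}_r(\A_f)$ which fixes the right translate of $\phi$ by $a(\tau_l\xi_f)$, and put
\[
\Gamma_l=g_0^{-1}\big(\mathbf{SU}_r(\Q)\cap\mathcal K_l\big)g_0 .
\]
This is an arithmetic lattice in $SL_2(\R)$, and $\Phi_l$ is left invariant under it.

Now (1) follows from \eqref{eq:torus}, \eqref{eq:bruhat} and \eqref{eq:partition}. The factor $\bar n(\iota y(1+v))$ is dropped at a cost of $O(y)$, since $\Phi_l$ has bounded derivatives.

For (2), the group $\mathbf{SU}_r$ is simply connected and $\mathbf{SU}_r(\R)$ is not compact. By strong approximation, $\mathbf{SU}_r(\A)=\mathbf{SU}_r(\Q)\,\mathbf{SU}_r(\R)\,\mathcal K_l$. With \eqref{eq:torus} this gives, for $\tau=\tau_le^{2\iota\theta}$,
\[
\int_{[\mathbf{SU}_r]}\phi\big(x\,a(\tau)\,a(\xi_f)\,g_0\,g\,a(c_0)\big)\,dx=\omega_\Pi(e^{\iota\theta})\int_{\Gamma_l\backslash SL_2(\R)}\Phi_l(hg)\,dh .
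\]
Integrate over $[\mathbf T]$ using \eqref{eq:partition}. The right side becomes the sum in (2), and the left side becomes zero by Proposition \ref{vanish}.
\end{proof}

\subsection{The decomposition}
Let $\delta$ and $A$ be constants for which Lemma \ref{low} holds for all the pairs $(\Gamma_l,\eta_l)$, and put
\[
\kappa=\frac{\delta}{2A+2}.
\]
Fix a nonnegative $\rho_0\in C_c^\infty(\frac12,2)$ with $\sum_X\rho_0(x/X)=1$ for $x>0$, where $X$ runs over all integral powers of $2$.

For $T^{\kappa-1}\le X\le\frac18$, let $A_X^\pm$ be the main term of \eqref{eq:ZG} with the extra factor $\rho_0(\pm v/X)$ in the integrand. Let $A_0$ be the total contribution of the smaller $X$, and $A_\infty$ that of the larger $X$. These involve only $|v|\le2T^{\kappa-1}$ and $|v|\ge\frac18$ respectively. Then
\begin{equation}\label{eq:decomp}
\int Z(t)w(t)\,dt=A_0+\sum_{T^{\kappa-1}\le X\le1/8}\big(A_X^++A_X^-\big)+A_\infty+O(T^{-1}\|w\|_1).
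\end{equation}

\section{Computing $A_X$}\label{sec:AX}

\subsection{Evaluating $A_0$ and $A_\infty$}

\begin{prop}\label{ends}
We have $A_0\ll T^{-\kappa}\|w\|_1$ and $A_\infty\ll TH^{-2}\mathcal N_H(w)$.
\end{prop}

\begin{proof}
In $A_0$ we have $y\asymp1/T$ and $|v|\le2T^{\kappa-1}$. Put $y_1=y(1-v^2)$ and $u=v/y_1$. Then $u\ll T^\kappa$ and
\[
n(v/\iota)\,a(y_1)=a(y_1)\,n(u/\iota).
\]
The right derivatives of order at most $A$ of the function $h\mapsto\Phi_l(h\,n(u/\iota))$ are $O(T^{2A\kappa})$. Apply Lemma \ref{low} to each term in Proposition \ref{cycles}(1). The main terms add up to zero by Proposition \ref{cycles}(2). Hence
\[
G(\sigma,y)\ll T^{2A\kappa-\delta}+T^{-1}\ll T^{-2\kappa}.
\]
By \eqref{eq:wt}, it follows that $A_0\ll T\cdot T^{\kappa-1}\cdot T^{-2\kappa}\|w\|_1$.

In $A_\infty$ we have $|\sigma|\ge\frac14$. Since $G$ is bounded,
\[
A_\infty\ll T\int_{|\sigma|\ge1/4}|\widetilde w(\sigma)|\,d\sigma\ll T\|\sigma^2\widetilde w\|_2 ,
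\]
and we apply \eqref{eq:wt} again.
\end{proof}

\subsection{Evaluating $A_X^\pm$}

\begin{prop}\label{middle}
For $T^{\kappa-1}\le X\le\frac18$,
\[
A_X^\pm\ll TX\min\{1,(HX)^{-2}\}\,\mathcal N_H(w)+T^{-1}\|w\|_1 .
\]
\end{prop}

\begin{proof}
On the support of the integrand we have $X\le|\sigma|\ll X$. Put
\[
E_X=\Big(\int_{|\sigma|\ge X}|\widetilde w(\sigma)|^2d\sigma\Big)^{1/2}.
\]
By \eqref{eq:wt}, $E_X\ll\min\{1,(HX)^{-2}\}\,\mathcal N_H(w)$. So it is enough to show that $A_X^\pm\ll TXE_X+T^{-1}\|w\|_1$.

Insert Proposition \ref{cycles}(1). The error $O(y)$ contributes $O(X^{1/2}E_X)$, which is $O(TXE_X)$. In the other terms we change variables from $(\sigma,y)$ to $(z,u)$, where
\[
v=\pm Xz,\qquad u=\frac{Xz}{y(1-v^2)},\qquad d\sigma\,\frac{dy}y=\frac{2X\,dz}{1-X^2z^2}\,\frac{du}u .
\]
Here $u\asymp TX\ge T^\kappa$, so $u\ge1$ for large $T$. We have
\[
n(v/\iota)\,a\big(y(1-v^2)\big)=a(Xz)\,g_u,\qquad g_u=n(\pm1/\iota)\,a(1/u).
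\]
Put $F_u(h)=\Phi_l(hg_u)$. The $l$-th term of $A_X^\pm$ is then
\begin{equation}\label{eq:AXl}
TX\int_{u\asymp TX}\Big(\iint\eta_l(\theta)\,k_u(z)\,F_u(e^{\theta J}d(Xz))\,d\theta\,dz\Big)\frac{du}u ,
\end{equation}
where
\[
k_u(z)=\rho_u(z)\,\widetilde w\big(\pm2\operatorname{artanh}(Xz)\big),\qquad \rho_u(z)=\frac{2\rho_0(z)}{1-X^2z^2}\,V\Big(\frac{TXz}{u(1-X^2z^2)}\Big).
\]

We check the hypotheses of Lemma \ref{high}. Although $F_u$ may oscillate rapidly, it varies slowly in the direction of $J$. Indeed, the number $\zeta=\pm1/\iota$ satisfies $\epsilon\zeta^2=1$, so
\[
g_u^{-1}Jg_u=\begin{pmatrix}-\epsilon\zeta&u(1-\epsilon\zeta^2)\\ \epsilon/u&\epsilon\zeta\end{pmatrix}=\begin{pmatrix}-\epsilon\zeta&0\\ \epsilon/u&\epsilon\zeta\end{pmatrix}.
\]
This matrix is bounded for $u\ge1$. Since $\Phi_l$ has bounded right derivatives, $\partial_\nu^jF_u(he^{\nu J})\ll_j1$ uniformly in $h$ and $u$.

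The function $k_u$ has the required form, with
\[
\rho=\rho_u,\qquad p(z)=X^{-1}\operatorname{artanh}(Xz),\qquad\lambda=\pm4tX .
\]
We may take $U=4TX\ge T^\kappa$. Also $\|b\|_1=\|w/\omega\|_1\ll\|w\|_1$ and $\|k_u\|_2\ll X^{-1/2}E_X$. So Lemma \ref{high} bounds \eqref{eq:AXl} by a constant times
\[
TX\big(E_X+X^{-1/2}T^{-\kappa M}\|w\|_1\big).
\]
Taking $M\ge2/\kappa$ finishes the proof.
\end{proof}

\section{Putting it all together}\label{sec:together}

\begin{proof}[Proof of Theorem \ref{main}]
Insert Propositions \ref{ends} and \ref{middle} into \eqref{eq:decomp}. There are $O(\log T)$ values of $X$. As they are powers of $2$,
\[
\sum_XX\min\{1,(HX)^{-2}\}\ll H^{-1}.
\]
Therefore
\[
\int Z(t)w(t)\,dt\ll\Big(\frac TH+\frac T{H^2}\Big)\mathcal N_H(w)+\Big(T^{-\kappa}+\frac{\log T}T\Big)\|w\|_1 .
\]
Since $H\ge1$ and $\kappa<1$, this is the theorem.
\end{proof}

\section{Counting the zeros}\label{sec:zeros}

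Fix a nonnegative $\chi\in C_c^\infty(0,1)$ with $\int\chi=1$.

\begin{lemma}\label{lower}
Let $T$ be large, let $T^{1/2}\le H\le T$, and suppose $[t_0,t_0+H]\subset[T,3T]$. Then
\[
\int|Z(t)|\,\chi\Big(\frac{t-t_0}H\Big)dt\ge\frac H2 .
\]
\end{lemma}

\begin{proof}
Put $Y=T^{10}$. For $T\le t\le 3T$, moving the contour to $\Re s=-\frac12$ gives
\begin{align*}
\sum_{n=1}^\infty\frac{a_ne^{-n/Y}}{n^{1/2+it}}&=\frac1{2\pi i}\int_{(1)}L(\tfrac12+it+s,\Pi)\Gamma(s)Y^sds\\
&=L(\tfrac12+it,\Pi)+O(T^{-2}).
\end{align*}
Integrate against $\chi((t-t_0)/H)$. The term $n=1$ gives $He^{-1/Y}$. By repeated integration by parts, the terms $n\ge2$ together give $O_M(H^{1-M}Y^2)$ for every $M$. So the integral of $L(\frac12+it,\Pi)$ against this weight is $H+O(1)$. The lemma follows because $|Z(t)|=|L(\frac12+it,\Pi)|$.
\end{proof}

\begin{prop}\label{intervals}
There is $C\ge1$ such that the following holds for all large $T$ and $T^{1/2}\le H\le T$. Suppose that $B$ disjoint open intervals of length $H$ lie in $[T,3T]$, and that $Z$ changes sign in none of them. Then $B\le CT^2H^{-3}$.
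\end{prop}

\begin{proof}
Let the intervals be $(t_j,t_j+H)$, and choose $e_j=\pm1$ so that $e_jZ\ge0$ on the $j$-th one. Put
\[
w(t)=\sum_{j=1}^Be_j\,\chi\Big(\frac{t-t_j}H\Big).
\]
Then $\|w\|_1=BH$ and $\mathcal N_H(w)\ll(BH)^{1/2}$. By Lemma \ref{lower} and Theorem \ref{main},
\[
\frac{BH}2\le\int Z(t)w(t)\,dt\ll\frac TH(BH)^{1/2}+T^{-\kappa}BH .
\]
For large $T$ the last term is absorbed into the left side, which leaves $BH\ll T^2H^{-2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gaps}]
Let $T$ be large. First take $H=(2CT^2)^{1/3}$. Then Proposition \ref{intervals} forces $B=0$. So $Z$ changes sign in $(T,T+H)$. This shows that the sequence $\gamma_n$ is infinite and that $\gamma_{n+1}-\gamma_n\ll\gamma_n^{2/3}$.

Next take $H=(2CT)^{1/2}$. The interval $[T,3T]$ contains at least $T/H$ disjoint open intervals of length $H$. At most $CT^2H^{-3}=T/(2H)$ of them contain no sign change. Hence $[T,3T]$ contains at least $T/(2H)\gg T^{1/2}$ of the $\gamma_n$.

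Finally we count the $n$ with $T\le\gamma_n\le2T$ and $\gamma_{n+1}-\gamma_n\ge H$. If $H>T$ there are none, by the first step. If $T^{1/2}\le H\le T$, Proposition \ref{intervals} applied to the intervals $(\gamma_n,\gamma_n+H)$ shows that there are $O(T^2H^{-3})$. If $H<T^{1/2}$ there are trivially $O(T/H)$, which is again $O(T^2H^{-3})$.

Now sum over dyadic ranges. The finitely many small $\gamma_n$ that remain contribute only when $H$ is bounded. This proves \eqref{eq:gaps}.
\end{proof}

\begin{remark}
Summing \eqref{eq:gaps} over dyadic values of $H$ shows that the gaps of length at least $H$ below height $T$ have total length $O(T^2H^{-2})$. So if $H/T^{1/2}\to\infty$, then for all $t\le T$ outside a set of measure $o(T)$, the interval $[t,t+H]$ contains some $\gamma_n$.
\end{remark}

\end{document}
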